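# The Quantum Query Complexity of Escaping from Saddle Points

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine, up to a constant factor, the number of quantum queries needed to find an $\epsilon$-approximate second-order stationary point of a smooth, Hessian Lipschitz function $f\colon\mathbb R^n\to\mathbb R$ in high dimension. It is $\Theta(\log n/\epsilon^{1.75})$. Zhang, Leng and Li gave a quantum algorithm with $\tilde O(\log^2 n/\epsilon^{1.75})$ evaluation queries, and later work removed one logarithm. The best published quantum lower bound for exact oracles was $\Omega(1/\epsilon^{1.5})$. We prove the lower bound $\Omega(\log n/\epsilon^{1.75})$. It holds even with exact gradients and Hessian-vector products in superposition, and even if only rounds of polynomially many parallel queries are counted. Technically, our main contribution is a Krylov-type bound for quantum algorithms that handles noncommuting matrices and respects the order in which they are queried.

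## 1 Introduction

Nonconvex objectives are usually too hard to minimize globally, so a standard goal is to reach a point that is nearly stationary and is not a strict saddle. Consider a twice-differentiable $f\colon\mathbb R^n\to\mathbb R$ with the following properties:

- the gradient of $f$ is $\ell$-Lipschitz;
- the Hessian of $f$ is $\rho$-Lipschitz;
- $f(0)-\inf f\le\Delta$.

Following Nesterov and Polyak [2], we call $x$ an *$\epsilon$-approximate local minimum* if

$$\|\nabla f(x)\|\le\epsilon,\qquad \lambda_{\min}(\nabla^2f(x))\ge-\sqrt{\rho\epsilon}.\tag{1}$$

Two dimensionless quantities describe the problem:

$$\mathcal N:=\frac{\Delta\sqrt\rho}{\epsilon^{3/2}},\qquad \kappa:=\frac{\ell}{\sqrt{\rho\epsilon}}.$$

An algorithm may have to leave about $\mathcal N$ saddle points, and a Krylov method finds an exit from each in about $\sqrt\kappa\log n$ steps.

Zhang, Leng and Li [1] introduced this problem to quantum computing. Their algorithm makes $\tilde O(\log^2n/\epsilon^{1.75})$ queries to the quantum evaluation oracle $U_f\colon|x,\zeta\rangle\mapsto|x,\zeta+f(x)\rangle$. They asked whether quantum algorithms can improve the dependence on $1/\epsilon$. The factor $\log^2n$ has since become $\log n$ [5, 6, 7], the same as for classical gradient methods. Two possibilities for improvement remained. Superposition might lower the exponent $1.75$, or it might allow the cost $\log n$ to be shared among many saddle points.

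### 1.1 Contributions

We rule out both possibilities in high dimension.

**Theorem 1 (Main result).** *There is an absolute constant $C$ such that, if $\kappa,\mathcal N\ge C$ and $n\ge(\kappa\mathcal N)^{10}$, the bounded-error quantum query complexity of finding a point satisfying (1) from $U_f$ is*

$$\Theta\big(\mathcal N\sqrt\kappa\log n\big)=\Theta\Big(\frac{\Delta\,\ell^{1/2}\rho^{1/4}}{\epsilon^{1.75}}\,\log n\Big).$$

The new part is the lower bound, stated in full as Theorem 3. The upper bound follows from known methods. We prove it in Appendix A.2 to confirm that no further logarithmic factors are hidden.

Technically, we build a chain of $\Theta(\mathcal N)$ saddle points, each of which appears only after the previous one has been left. The difficulty is that the Hessian is Lipschitz. At each saddle it has the form $W-P$, and only the small matrix $P$ can be switched on late. The large matrix $W$ is visible from the first query, so the algorithm can preprocess it while working on earlier saddles. We must show that $\Omega(\sqrt\kappa\log n)$ further queries are needed after $P$ appears. This takes two ingredients.

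- *A quantum Krylov bound that respects the order of queries* (Theorem 2). We trace the output vector backwards through the algorithm and express it through words in $W$ and $P$. A quadratic form built from the angular momentum of the hidden rotation is monotone along this process. The monotonicity is exact, so no factor is lost per query.
- *A saddle that resists preprocessing* (Proposition 1). The matrix $W$ describes many paths, and $P$ closes each path into a loop with a phase. Only the loop with phase zero has negative curvature. Each turn around a loop costs $\Omega(\sqrt\kappa)$ queries, and $\Omega(\log n)$ turns are needed to single out that loop.

The lower bound has two further features.

- *Stronger oracles.* Each query may return the exact value, the gradient and a Hessian-vector product.
- *Parallel queries.* The bound applies to the number of rounds when each round contains $p$ queries, provided $n\ge(p\kappa\mathcal N)^{10}$.

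| Reference | Queries | Model |
|---|---|---|
| [1] | $\tilde O(\log^2n/\epsilon^{1.75})$ | Quantum evaluation |
| [5] | $\tilde O(\log n/\epsilon^{1.75})$ | Classical gradient |
| [7] | $\tilde O(\log n/\epsilon^{1.75})$ | Quantum evaluation |
| [11, 12, 13] | $\Omega(1/\epsilon^{1.75})$ | Classical gradient |
| [9] | $\Omega(1/\epsilon^{1.5})$ | Quantum, exact oracle |
| [7] | $\Omega(1/\epsilon^{12/7})$ | Quantum, noisy oracle |
| **this work** | $\Omega(\log n/\epsilon^{1.75})$ | Quantum, exact oracle |

*Table 1: Bounds for finding approximate local minima in high dimension, with $\Delta,\ell,\rho$ fixed.*

### 1.2 Related Work

The rate $\tilde O(\log n/\epsilon^{1.75})$ was first obtained with Hessian-vector products [3, 4]. Jordan's algorithm [8] turns gradient methods into quantum algorithms that use only function values.

For first-order stationary points, Carmon et al. [10] proved the lower bound $\Omega(\epsilon^{-3/2})$ for randomized algorithms and $\Omega(\epsilon^{-12/7})$ for deterministic gradient methods. Zhou [11] improved the latter to $\Omega(\epsilon^{-7/4})$, and [12, 13] extended this to randomized methods. These results are classical and have no factor $\log n$. The closest construction to ours is that of H. Zhang et al. [12]. It also leaves large quadratic blocks visible, gates bounded couplings between them, and releases the blocks on a fixed schedule. Its gates reveal right-hand sides of linear systems, whereas ours reveal matrices. We replace its classical transcript argument by Theorem 2.

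For a single eigenvector problem, Simchowitz, El Alaoui and Recht [14] proved a classical lower bound of order $\log n/\sqrt{\mathrm{gap}}$. Reductions from adaptive classical algorithms to block Krylov methods appear in [15, 16].

On the quantum side, [7, 9] use hybrid arguments in the style of [19, 20], as we do in Section 4.2. Childs [17] and Augustino et al. [18] proved lower bounds for real matrix-vector queries by bounding the rank of Fourier frequencies, and [18] obtains $\Omega(\min\{\sqrt\kappa,n\})$ for convex quadratics. We also use a low-rank property of the algorithm's state. However, rank alone does not record which matrix was queried when, and our problem depends on that order.

### 1.3 Open Questions

- What is the quantum complexity in moderate dimension? Some condition on $n$ is necessary, since cubic Newton steps [2] need only $O(n\mathcal N)$ gradients, and better trade-offs are known for first-order stationarity [24]. We have not optimized the exponent $10$.
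- How much adversarial noise in $U_f$ can be tolerated at the optimal query complexity? The known thresholds [7] are far apart.

### 1.4 Organization

Section 2 proves the quantum Krylov bound, and Section 3 constructs one hard saddle. Section 4 chains the saddles and proves the lower bound. Appendix A contains a deferred proof, the matching algorithm and the existing results that we use.

## 2 Quantum Queries to Rotated Quadratic Forms

An algorithm works in a space $\mathcal V=L^2(\Omega)$, where $\omega\in\Omega$ lists the contents of all its registers. It starts from a fixed unit vector $\Psi_0$, alternates oracle rounds with unitaries independent of the input, and finally measures $\omega$. Random bits and intermediate measurements are purified as usual.

### 2.1 A Krylov Bound for Quantum Algorithms

Let $W,P$ be real symmetric $h\times h$ matrices of the form

$$W=(W_\circ\otimes I_K)\oplus W_*,\qquad P=(P_\circ\otimes I_K)\oplus P_*,\tag{2}$$

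where $W_\circ,P_\circ$ are $D\times D$. Let $u$ be a common unit eigenvector of $W$ and $P$. The unknown input is a Haar-random $R\in O(h)$.

A *quadratic round of width $p$* multiplies the state by $e^{i\Theta}$, where

$$\Theta(R,\omega)=\frac12\sum_{M\in\{W,P\}}\operatorname{tr}\big(M\,R\,S_M(\omega)\,R^{\mathsf T}\big).\tag{3}$$

Here $S_W(\omega)$ and $S_P(\omega)$ are real symmetric matrices, of any magnitude, whose ranges lie in a common $p$-dimensional subspace $\Sigma(\omega)$. The round is *$P$-free* if $S_P\equiv0$.

Let $\mathcal W_{r,T}$ be the set of formal words $wW^j$, where $w$ has at most $r$ letters from $\{W,P\}$ and $0\le j\le T$.

**Theorem 2.** *Suppose that every complex linear combination $q$ of words in $\mathcal W_{r,T}$ satisfies*

$$|\langle u,q(W,P)u\rangle|^2\le\Lambda\,\|q(W_\circ,P_\circ)\|_F^2,\tag{4}$$

*and that $K\ge18Dp(T+1)$. Consider an algorithm with at most $T$ quadratic rounds of width $p$, all but the last $r$ of which are $P$-free. If it outputs $x\in\mathbb R^h$ with $\|x\|\le1$, then*

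$$\mathbb E\,\langle u,Rx\rangle^2\le\frac{10\Lambda p(T+1)}{K}.$$

Intuitively, condition (4) says that no available polynomial is much larger on $u$ than on one of the $K$ identical copies in (2). The theorem says that a quantum algorithm can then do little better than applying such polynomials to random vectors.

### 2.2 The Angular Momentum Matrix

Let $V$ be a unitary representation of $O(h)$, and let $J_{ij}$ be the action of the Lie algebra element $E_{ij}-E_{ji}$. Define a self-adjoint operator $\mathsf J$ on $V\otimes\mathbb C^h$ by

$$(\mathsf JY)_i=\sum_jJ_{ij}Y_j .$$

This matrix of generators is classical [21]. We say that $V$ *has at most $k$ rows* if each irreducible constituent is indexed by a Young diagram with at most $k$ rows. In that case $\mathsf J$ has a wide spectral gap, and we need the following inequality for its resolvent inside the gap.

**Lemma 1.** *Let $V$ have at most $k$ rows. Let $\pi_1,\dots,\pi_D\colon\mathbb R^h\to\mathbb R^K$ be the coordinate projections onto $D$ mutually orthogonal copies of $\mathbb R^K$. If $K\ge2Dk+2$ and $k<z<K/D-k$, then $\mathsf J-z$ has a bounded inverse, and all $Y_1,\dots,Y_D\in V\otimes\mathbb C^h$ satisfy*

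$$\sum_{b=1}^D\langle Y_b,(\mathsf J-z)^{-1}Y_b\rangle\le\frac{\big\|\sum_b\pi_bY_b\big\|^2}{K-D(k+z)}.$$

The proof is deferred to Appendix A.1. We apply the lemma to functions of the hidden rotation.

Let $\mathcal H_k\subseteq L^2(O(h))$ be the closed span of all polynomials in $RX$, where $X$ ranges over fixed $h\times k$ matrices. Multiplication by a continuous function of $RX$, with $X$ of size $h\times p$, maps $\mathcal H_k$ into $\mathcal H_{k+p}$. The space $\mathcal H_k$ is invariant under left and right translations. It has at most $k$ rows for the left action by Fact 2 in Appendix A.3, and hence also for the right action by the Peter–Weyl theorem.

Write $\mathsf J$ and $\mathsf J'$ for the operators of the left and right actions. Thus $J_{ij}$ differentiates along $R\mapsto(E_{ji}-E_{ij})R$, and $J'_{ab}$ differentiates along $R\mapsto R(E_{ab}-E_{ba})$. Under the hypotheses of Theorem 2, set

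$$k:=4p(T+1),\qquad z:=k+p,\qquad \mathsf G:=(\mathsf J-z)^{-1}\ \text{ on }\ \mathcal H_k\otimes\mathbb C^h .$$

Since $D(k+z)\le K/2$, Lemma 1 applies with denominator at least $K/2$.

Although $\mathsf G$ is indefinite, it is nonnegative on the vectors that a query can create.

**Lemma 2.** *Let $\Sigma\subseteq\mathbb R^h$ have dimension $p$, and let $\tilde Y\in\mathcal H_{k-p}\otimes\Sigma$. Then $Y(R):=R\tilde Y(R)$ satisfies $\langle Y,\mathsf GY\rangle\ge0$.*

*Proof.* By density we may assume that $\tilde Y$ is smooth. The definitions of the two actions give

$$J_{ij}=-\sum_{a,b}R_{ia}R_{jb}J'_{ab},\qquad \sum_jJ_{ij}R_{jb}=(h-1)R_{ib}.$$

By the product rule, every smooth vector-valued $\tilde Z$ therefore satisfies

$$\mathsf J(R\tilde Z)=R\,(h-1-\mathsf J')\tilde Z.\tag{5}$$

Put $z':=h-1-z$. Since $h\ge2k+p+2$, we have $k<z'<h-p-k$. Apply Lemma 1 to the right action, with $D=1$ and with $\pi_1$ the projection onto $\Sigma^\perp$. As $\pi_1\tilde Y=0$, we get $\langle\tilde Y,(\mathsf J'-z')^{-1}\tilde Y\rangle\le0$.

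The function $Z:=-R(\mathsf J'-z')^{-1}\tilde Y$ lies in $\mathcal H_k\otimes\mathbb C^h$, and (5) gives $(\mathsf J-z)Z=Y$. Hence

$$\langle Y,\mathsf GY\rangle=\langle Y,Z\rangle=-\langle\tilde Y,(\mathsf J'-z')^{-1}\tilde Y\rangle\ge0.\qquad\square$$

### 2.3 Proof of the Krylov Bound

We may assume that $S_W$ and $S_P$ are bounded. Indeed, replace them by zero wherever either norm exceeds a threshold. As the threshold grows, the final states converge by dominated convergence.

We regard states as $\mathcal V$-valued functions of $R$ and omit the factor $\mathcal V$ from the notation. The final state $\Psi_T$ lies in $\mathcal H_{pT}$. All functions of $R$ below are smooth. This holds because the phases have bounded derivatives, and because $\mathsf G$ is bounded and commutes with the action of $O(h)$ on vector-valued functions.

For a word $w$, write $w_\circ:=w(W_\circ,P_\circ)$ and $\Gamma_{w,w'}:=\operatorname{tr}(w_\circ^{\mathsf T}w'_\circ)$. For a finite family $\mathbf Y=(Y_w)$ in $\mathcal H_k\otimes\mathbb C^h$, indexed by words, define

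$$\operatorname{ev}(\mathbf Y):=\sum_ww(W,P)\,Y_w,\qquad \mathcal B(\mathbf Y):=\sum_{w,w'}\Gamma_{w,w'}\langle Y_w,\mathsf GY_{w'}\rangle .$$

With $Y^{ab}:=\sum_w(w_\circ)_{ab}Y_w$, we can also write

$$\mathcal B(\mathbf Y)=\sum_{a,b=1}^D\langle Y^{ab},\mathsf GY^{ab}\rangle.\tag{6}$$

By (2), $\pi_a\operatorname{ev}(\mathbf Y)=\sum_b\pi_bY^{ab}$. Applying Lemma 1 for each $a$ and summing gives

$$\mathcal B(\mathbf Y)\le\frac2K\,\|\operatorname{ev}(\mathbf Y)\|^2.\tag{7}$$

The next lemma moves a family backwards through one round.

**Lemma 3.** *Let $O=e^{i\Theta}$ be a quadratic round, and let $\mathbf Y'$ have entries in $\mathcal H_j\otimes\mathbb C^h$ with $j+3p\le k$. There is a family $\mathbf Y$ with entries in $\mathcal H_{j+3p}\otimes\mathbb C^h$ such that*

$$\operatorname{ev}(\mathbf Y)=O^{-1}\operatorname{ev}(\mathbf Y'),\qquad \mathcal B(\mathbf Y)\ge\mathcal B(\mathbf Y').$$

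*Each word of $\mathbf Y$ is a word of $\mathbf Y'$ with at most one letter appended on the right. If the round is $P$-free, that letter is $W$.*

*Proof.* Put $\mathsf X_M:=RS_MR^{\mathsf T}$. On functions of $y=Rx$, the operator $J_{ij}$ acts as $y_i\partial_j-y_j\partial_i$. Diagonalizing each $S_M$ in (3), we obtain

$$O^{-1}\mathsf JO=\mathsf J+\mathsf D,\qquad \mathsf D:=i\sum_M(\mathsf X_MM-M\mathsf X_M).\tag{8}$$

Let $Z_w:=O^{-1}\mathsf GY'_w$. Then (8) gives

$$O^{-1}Y'_w=(\mathsf J-z+\mathsf D)Z_w,\qquad \mathcal B(\mathbf Y')=\sum_{w,w'}\Gamma_{w,w'}\langle Z_w,(\mathsf J-z+\mathsf D)Z_{w'}\rangle.\tag{9}$$

Define a family $\mathbf N$ as follows. For each $w$ and $M$, add $i\mathsf X_MMZ_w$ to the entry indexed by $w$, and add $-i\mathsf X_MZ_w$ to the entry indexed by $wM$. Then $\operatorname{ev}(\mathbf N)=\sum_ww(W,P)\mathsf DZ_w$. Consequently

$$Y_w:=(\mathsf J-z)Z_w+N_w$$

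has the required value of $\operatorname{ev}$ and uses only the stated words.

We have $Z_w\in\mathcal H_{j+p}\otimes\mathbb C^h$. For each fixed $\omega$, every $N_w$ has the form $R\tilde N_w$ with $\tilde N_w\in\mathcal H_{j+2p}\otimes\Sigma(\omega)$. So the entries of $\mathbf Y$ lie in $\mathcal H_{j+3p}\otimes\mathbb C^h$. Moreover, Lemma 2 and (6) give $\mathcal B(\mathbf N)\ge0$.

Now expand

$$\mathcal B(\mathbf Y)=\sum_{w,w'}\Gamma_{w,w'}\langle Z_w,(\mathsf J-z)Z_{w'}\rangle+2\operatorname{Re}\sum_{w,w'}\Gamma_{w,w'}\langle Z_w,N_{w'}\rangle+\mathcal B(\mathbf N).$$

The sum in the middle term equals

$$\sum_M\sum_{w,w'}\Gamma_{w,w'}\langle Z_w,i\mathsf X_MMZ_{w'}\rangle\;-\;i\sum_M\sum_{w,w'}\Gamma_{w,w'M}\langle Z_w,\mathsf X_MZ_{w'}\rangle .$$

By cyclicity of the trace, $\Gamma_{w,w'M}=\operatorname{tr}(w_\circ^{\mathsf T}w'_\circ M_\circ)$ is real and symmetric in $(w,w')$. Since $\mathsf X_M$ is self-adjoint, the second part is purely imaginary. Twice the real part of the first part is $\sum_{w,w'}\Gamma_{w,w'}\langle Z_w,\mathsf DZ_{w'}\rangle$. Comparing with (9), we conclude that

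$$\mathcal B(\mathbf Y)=\mathcal B(\mathbf Y')+\mathcal B(\mathbf N)\ge\mathcal B(\mathbf Y').\qquad\square$$

We can now prove Theorem 2.

*Proof of Theorem 2.* Let $\alpha:=\mathbb E\langle u,Rx\rangle^2$, where $x=x(\omega)$ is the output. Define

$$Y^{\rm out}:=\langle u,Rx\rangle\,\Psi_T\,Rx\ \in\ \mathcal H_{pT+2}\otimes\mathbb C^h .$$

Then $\langle\Psi_T\otimes u,Y^{\rm out}\rangle=\alpha$ and $\|Y^{\rm out}\|^2\le\alpha$. Regard $Y^{\rm out}$ as a family supported on the empty word. By Lemma 2 it has $\mathcal B\ge0$.

Run the algorithm backwards. Its input-independent unitaries commute with $\mathsf G$, $W$ and $P$, so we apply their inverses to each entry without changing $\mathcal B$. For oracle rounds we use Lemma 3, which is allowed because $pT+2+3pT\le k$. We arrive at a family $\mathbf Y$ indexed by $\mathcal W_{r,T}$ with

$$\langle\Psi_0\otimes u,\operatorname{ev}(\mathbf Y)\rangle=\alpha,\qquad\|\operatorname{ev}(\mathbf Y)\|^2\le\alpha,\qquad\mathcal B(\mathbf Y)\ge0.$$

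Split $Y_w=Y_w^0+Y_w^\perp$, where $Y_w^0$ is the average over $R$. Both $\mathsf G$ and $\operatorname{ev}$ respect this orthogonal splitting, and $\mathsf G=-1/z$ on constant functions. Hence $\mathcal B(\mathbf Y)\ge0$ and (7) imply

$$\frac1z\sum_{w,w'}\Gamma_{w,w'}\langle Y_w^0,Y_{w'}^0\rangle\le\mathcal B(\mathbf Y^\perp)\le\frac{2\alpha}K.\tag{10}$$

Put $c_w:=\langle\Psi_0\otimes u,Y_w^0\rangle$ and $q:=\sum_wc_ww$. Since $\Gamma$ is positive semidefinite, (10) gives $\|q(W_\circ,P_\circ)\|_F^2\le2z\alpha/K$. Since $\Psi_0$ does not depend on $R$ and $u$ is a common eigenvector, $\alpha=\langle u,q(W,P)u\rangle$. Condition (4) now yields $\alpha^2\le2z\Lambda\alpha/K$. The theorem follows from $z\le5p(T+1)$. $\square$

## 3 A Saddle Point That Resists Preprocessing

We next construct matrices that satisfy (4) for long words.

**Proposition 1.** *Let $m,K\ge1$ and $d\ge3$ be integers, and put $D=6m(2d+1)$ and $h=DK+3m$. There are matrices $W,P$ of the form (2) and a unit vector $u$ such that:*

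1. *$0\preceq W\preceq(144m^2+11)I$ and $0\preceq P\preceq12I$;*
2. *$Wu=11u$, $Pu=12u$, and $W-P\succeq I$ on $u^\perp$;*
3. *condition (4) holds with $r=md$ and $\Lambda=e^{7d}$, for every $T$.*

Thus $W-P$ has exactly one negative eigenvalue, equal to $-1$. The construction uses the familiar fact that a magnetic flux through a loop affects only those walks that wind around the loop.

*Proof.* Let $L$ be the Laplacian of the path on $3m$ vertices. Its kernel consists of the constant vectors. Its other eigenvalues are at most $4$ and at least $4\sin^2(\pi/6m)\ge4/(9m^2)$. Define $B_\varphi\colon\mathbb C^{3m}\to\mathbb C^m$ by

$$(B_\varphi y)_j:=y_{j+2m}-e^{i\varphi}y_j,$$

so that $\|B_\varphi\|^2=2$. Set

$$A:=36m^2L+11I,\qquad Q_\varphi:=12I-6B_\varphi^*B_\varphi,\qquad\varphi_l:=\pi+\frac{\pi l}{2d}\quad(-d\le l\le d).$$

Take $W_\circ:=\bigoplus_lA$ and $P_\circ:=\bigoplus_lQ_{\varphi_l}$, viewed as real symmetric $D\times D$ matrices through $\mathbb C=\mathbb R^2$. On the remaining summand $\mathbb R^{3m}$, take $W_*:=A$ and $P_*:=Q_0$, and let $u$ be the constant unit vector. Item 1 is immediate.

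For item 2, write $y=\bar y+y^\perp$, with $\bar y$ constant and $y^\perp$ orthogonal to the constants. Then

$$\langle y,(A-Q_\varphi)y\rangle\ge16\|y^\perp\|^2+6\|B_\varphi y\|^2-\|y\|^2.$$

For $\varphi=0$ we have $Au=11u$ and $Q_0u=12u$, and the right side is at least $15\|y\|^2$ when $\bar y=0$. For $\varphi\in[\pi/2,3\pi/2]$ we have $\|B_\varphi\bar y\|^2\ge\frac23\|\bar y\|^2$, so

$$6\|B_\varphi y\|^2\ge3\|B_\varphi\bar y\|^2-6\|B_\varphi y^\perp\|^2\ge2\|\bar y\|^2-12\|y^\perp\|^2.$$

It follows that $A-Q_{\varphi_l}\succeq I$ for every $l$.

For item 3, let $w$ be a word with at most $r=md$ letters, and expand an entry of $w(A,Q_\varphi)$ as a sum over walks. A factor $A$ moves the walk by at most one vertex. A factor $Q_\varphi$ either stays in place or jumps by $\pm2m$ while contributing $e^{\pm i\varphi}$. The total displacement is less than $3m$, so a walk with total phase $e^{i\nu\varphi}$ satisfies $2m|\nu|\le3m+md$. Hence $|\nu|\le d$. Multiplying on the right by a power of $A$ adds no dependence on $\varphi$.

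Therefore, for each $q$ as in (4), the function $t(\varphi):=\langle u,q(A,Q_\varphi)u\rangle$ is a trigonometric polynomial of degree at most $d$. Interpolate $e^{id\varphi}t(\varphi)$ at the $2d+1$ points $\zeta_l=e^{i\varphi_l}$, which satisfy $|\zeta_l-\zeta_j|\ge|l-j|/d$. This gives $t(0)=\sum_lc_l\,t(\varphi_l)$, where

$$\sum_l|c_l|=\sum_l\prod_{j\ne l}\frac{|1-\zeta_j|}{|\zeta_l-\zeta_j|}\le\sum_l\frac{(2d)^{2d}}{(d+l)!\,(d-l)!}\le(2e)^{2d}.$$

After complexification, $q(W_\circ,P_\circ)$ contains each $q(A,Q_{\varphi_l})$ as an orthogonal direct summand. So $|t(\varphi_l)|\le\|q(W_\circ,P_\circ)\|_F$. Since $t(0)=\langle u,q(W,P)u\rangle$ and $(2e)^{4d}\le e^{7d}$, condition (4) follows. $\square$

## 4 Lower Bound for Escaping from a Chain of Saddle Points

We allow the algorithm the stronger oracle

$$|x,v,\zeta\rangle\mapsto\big|x,v,\ \zeta+\big(f(x),\nabla f(x),\nabla^2f(x)v\big)\big\rangle.\tag{11}$$

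After a Fourier transform on $\zeta$, with dual variables $(\theta,\xi,\xi')$, this oracle is multiplication by

$$\exp\big(i\,(\theta+\partial_\xi+\partial_{\xi'}\partial_v)f(x)\big).\tag{12}$$

The oracle $U_f$ is the case $\xi=\xi'=0$. Inverse and controlled queries also have the form (12).

**Theorem 3.** *There are absolute constants $c,C>0$ with the following property. Suppose that $\kappa,\mathcal N\ge C$, $p\ge1$ and $n\ge(p\kappa\mathcal N)^{10}$. There is a distribution over $C^\infty$ functions on $\mathbb R^n$, each satisfying the three assumptions of Section 1, such that any quantum algorithm with at most*

$$c\,\mathcal N\sqrt\kappa\,\log n$$

*rounds of $p$ parallel queries to (11) outputs a point satisfying (1) with probability at most $n^{-1/5}$.*

### 4.1 The Hard Function

Take $W,P,u$ from Proposition 1. Fix two smooth functions $\chi,g\colon\mathbb R\to[0,1]$:

- $\chi$ is nonincreasing, equals $1$ on $(-\infty,1]$, and vanishes on $[2,\infty)$;
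- $g$ is nondecreasing, vanishes on $(-\infty,\frac14]$, and equals $1$ on $[\frac13,\infty)$.

For $y\in\mathbb R^h$, put

$$\psi(y):=\tfrac12\chi(\|y\|^2)\langle y,Py\rangle\in[0,12],\qquad s(y):=\frac{\langle u,y\rangle^2}{1+\|y\|^2}.$$

Let $y_1,\dots,y_N\in\mathbb R^h$, and let $y_0$ contain any remaining coordinates. For $1\le j\le N$, define

$$F_j(y):=\frac12\|y_0\|^2+\frac12\sum_{i=1}^N\langle y_i,Wy_i\rangle-\psi(y_1)-\sum_{i=2}^jg(s(y_{i-1}))\,\psi(y_i).$$

The hard function is $F:=F_N$. Block $i$ becomes a saddle only when block $i-1$ has aligned with $u$.

**Lemma 4.** *There is an absolute constant $C_0\ge1$ such that $\|\nabla^2F\|\le144m^2+C_0$, $\|\nabla^3F\|\le C_0$, and $F(0)-\inf F\le12N$.*

*Proof.* The last claim follows from $W\succeq0$ and $\psi\le12$.

Along any unit direction, the first three derivatives of $\psi$ are bounded by an absolute constant, because $\|P\|\le12$ and $\psi$ vanishes for $\|y\|^2\ge2$. The same holds for $s$, since every such derivative of its numerator or denominator is at most twice the denominator in absolute value. By polarization, each term $g(s(y_{i-1}))\psi(y_i)$ has second and third derivatives of bounded operator norm.

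The terms with even $i$ depend on disjoint sets of variables, as do the terms with odd $i$. A sum over disjoint sets of variables obeys the same operator-norm bound as its terms. The first two claims follow. $\square$

**Lemma 5.** *If $\|\nabla F(y)\|\le\frac12$ and $\nabla^2F(y)\succeq-\frac12I$, then $s(y_i)\ge\frac13$ for all $1\le i\le N$.*

*Proof.* We use induction on $i$. By the induction hypothesis, or by definition when $i=1$, the coefficient of $\psi(y_i)$ in $F$ is $-1$. With the other blocks fixed, and up to an additive constant, $F$ is the following function of $y=y_i$:

$$\Phi(y)=\tfrac12\langle y,Wy\rangle-\psi(y)-b\,g(s(y)),\qquad b\ge0.$$

Write $y=au+y^\perp$ with $y^\perp\perp u$. Since $u$ is a common eigenvector,

$$\langle y^\perp,\nabla\Phi\rangle=\langle y^\perp,(W-\chi P)y^\perp\rangle-\chi'\,\|y^\perp\|^2\langle y,Py\rangle-b\,g'\,\langle y^\perp,\nabla s\rangle\ \ge\ \|y^\perp\|^2.$$

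Here we used $\chi\le1$, $\chi'\le0$, $P\succeq0$ and $\langle y^\perp,\nabla s\rangle\le0$. Hence $\|y^\perp\|\le\frac12$.

Suppose that $\|y\|\le1$. Then $\partial_u\Phi=-a-b\,g'\,\partial_us$, and $\partial_us$ has the sign of $a$. So $|a|\le\frac12$ and $s(y)\le\frac15$. Thus $g\circ s$ vanishes near $y$, and $\partial_u^2\Phi=-1$. This contradicts the Hessian condition.

Therefore $\|y\|>1$, and

$$s(y)\ge\frac{\|y\|^2-1/4}{1+\|y\|^2}\ge\frac38.\qquad\square$$

### 4.2 Proof of the Lower Bound

*Proof of Theorem 3.* We choose

$$m:=\Big\lfloor\sqrt{\frac{\kappa}{2(144+C_0)}}\Big\rfloor,\qquad N:=\Big\lfloor\frac{\mathcal N}{96C_0^2}\Big\rfloor,\qquad d:=\Big\lfloor\frac{\ln n}{28}\Big\rfloor,$$

$$r:=md,\qquad T:=Nr,\qquad K:=\Big\lfloor\frac{n/N-3m}{D}\Big\rfloor,$$

with $D$ and $h$ as in Proposition 1. Taking $C$ large makes $n$ large and ensures that $m,N\ge1$ and $d\ge3$. Then $Nh\le n$ and $T=\Theta(\mathcal N\sqrt\kappa\log n)$. We also have $pT\le n^{1/10}d$ and $ND\le18T$. These imply

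$$K\ge\frac n{36T}\ge72Dp(T+1),\qquad e^{7d}\le n^{1/4}.\tag{13}$$

Let $\mu:=2\sqrt{\rho\epsilon}$ and $\sigma:=C_0\mu/\rho$. Draw $R_1,\dots,R_N\in O(h)$ independently from Haar measure, and set

$$y_0:=x_0/\sigma,\qquad y_i:=R_ix_i/\sigma,\qquad f_j(x):=\mu\sigma^2F_j(y),\qquad f:=f_N.$$

By Lemma 4, the gradient of $f$ is Lipschitz with constant $\mu(144m^2+C_0)\le\ell$. Its Hessian is Lipschitz with constant $\mu C_0/\sigma=\rho$, and its initial gap is at most $12N\mu\sigma^2\le\Delta$. If $x$ satisfies (1), then $y$ satisfies the hypotheses of Lemma 5. So a successful output has $s(y_N)\ge\frac13$.

Fix an algorithm with $T$ rounds, adding trivial rounds if necessary. Divide the rounds into $N$ consecutive windows of length $r$. In the *scheduled run*, we answer every query in window $j$ using $f_j$ in place of $f$. We first analyze this run and then compare it with the real one.

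Consider one of the $p$ query points of a round in window $j$, and a block $i\ge j$. Condition on all rotations other than $R_i$. Every earlier round used a function $f_{j'}$ with $j'\le i$, and such a function has the form

$$\frac\mu2\big\langle R_ix_i,(W-c(x)P)R_ix_i\big\rangle+(\text{terms independent of }R_i).$$

The scalar function $c$ does not depend on $R_i$, since $\|R_ix_i\|=\|x_i\|$. Moreover, $c\equiv0$ unless $j'=i$, which can occur only in the last $r$ rounds.

Apply the differential operator in (12) to this expression. The part that depends on $R_i$ is a linear combination of terms $\langle R_i\eta,MR_i\eta'\rangle$, where $M\in\{W,P\}$ and $\eta,\eta'\in\{x_i,v_i,\xi_i,\xi'_i\}$. The coefficients do not depend on $R_i$. The remaining phase can be absorbed into the algorithm's own unitaries. So each earlier round is a quadratic round of width $4p$, and all but the last $r$ are $P$-free.

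Apply Theorem 2, with the output taken to be $x_i/\sqrt{\sigma^2+\|x_i\|^2}$. Its hypotheses hold by Proposition 1 and (13). We obtain

$$\mathbb E\,s(y_i)\le\beta:=\frac{40\,e^{7d}\,p(T+1)}{K}=O\big(pT^2n^{-3/4}\big).\tag{14}$$

The same argument applies to block $N$ of the final output. By Markov's inequality, the scheduled run succeeds with probability at most $3\beta$.

The functions $f$ and $f_j$ agree on the open set where $s(y_i)<\frac14$ for all $i\ge j$, so their oracles agree there. By (14) and a union bound, each round of the scheduled run has query mass at most $4pN\beta$ outside this set, averaged over the rotations.

Now replace scheduled rounds by real rounds one at a time, starting with the last. Each replacement acts on a state of the scheduled run. It changes the final state by at most $2\sqrt{4pN\beta}$, in the $L^2$ norm that also averages over the rotations. Hence

$$\sqrt{\Pr[\text{the real run succeeds}]}\le\sqrt{3\beta}+4T\sqrt{pN\beta}\le6T\sqrt{pN\beta}.$$

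The success probability is therefore

$$O\big(p^2T^5n^{-3/4}\big)=O\big(n^{-1/4}\log^5n\big),$$

which is at most $n^{-1/5}$ when $C$ is large enough. $\square$

Theorem 1 follows from Theorem 3 with $p=1$ and from Proposition 2 in Appendix A.2.

## A Auxiliary Lemmas

### A.1 Proof of the Resolvent Inequality

We prove Lemma 1. All the operators involved respect a decomposition of $V$ into irreducibles, so we may take $V=V_\lambda$. The idea is that restricting to a subgroup preserves every positive direction of $\mathsf J-z$.

**The spectral gap.** Expanding the Casimir operator on $V_\lambda\otimes\mathbb C^h$ shows that $\mathsf J$ acts on the constituent $V_{\lambda'}$ by the scalar $(c_\lambda+h-1-c_{\lambda'})/2$. By Fact 1, this scalar is

$$\begin{cases}i-1-\lambda_i\le k&\text{if }\lambda'\text{ adds a box in row }i,\\ h-1+\lambda_i-i\ge h-k&\text{if }\lambda'\text{ removes a box from row }i.\end{cases}$$

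So $\mathsf J$ has no spectrum in $(k,h-k)$, and this interval contains $z$. Let $\nu_h(V)$ count the eigenvalues above the gap, with multiplicity. This count is additive in $V$, and

$$\nu_h(V_\lambda)=\sum_{\lambda'=\lambda-\square}\dim V_{\lambda'}.$$

**Counting eigenvalues.** Let $\mathcal P_e$ be the space of homogeneous polynomials of degree $e$ on $\mathbb R^{h\times k}$. The Pieri rule in Fact 2 gives, for each $e'\ge1$,

$$\sum_{|\lambda|=e'}\nu_h(V_\lambda)\dim F_\lambda=k\sum_{|\lambda'|=e'-1}\dim V_{\lambda'}\dim F_{\lambda'}.$$

Together with the graded decomposition in Fact 2, this yields

$$\nu_h(\mathcal P_e)=k\dim\mathcal P_{e-1}.\tag{15}$$

Let $O(K)$ act simultaneously on the $D$ copies of $\mathbb R^K$ and trivially on their orthogonal complement. A polynomial in $k$ vectors of $\mathbb R^h$ is a polynomial in $Dk$ vectors of $\mathbb R^K$ and some invariant scalar variables. Hence $V_\lambda$, which occurs in $\mathcal P_{|\lambda|}$, has at most $Dk$ rows as a representation of $O(K)$. Its operator $\mathsf J_K$ therefore has no spectrum in $(Dk,K-Dk)$. The computation that gave (15) now gives

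$$\nu_K(\mathcal P_e)=Dk\dim\mathcal P_{e-1}=D\,\nu_h(\mathcal P_e).\tag{16}$$

**Compression.** Let $M$ be the direct sum of $D$ copies of $\mathsf J-z$. Define $\iota\colon V\otimes\mathbb C^K\to(V\otimes\mathbb C^h)^D$ by $\iota Y:=(\pi_b^*Y)_{b\le D}$. Then

$$M_1:=\iota^*M\iota=\sum_b\pi_b\mathsf J\pi_b^*-Dz=\mathsf J_K-Dz.$$

Since $Dk<Dz<K-Dk$, the matrix $M_1$ is invertible. It has $\nu_K(V)$ positive eigenvalues, each at least $K-D(k+z)$.

A compression cannot have more positive eigenvalues than the original matrix. Thus $\nu_K(V_\lambda)\le D\nu_h(V_\lambda)$ for every $\lambda$ with at most $k$ rows. By (16), the sum of these inequalities over the constituents of $\mathcal P_{|\lambda|}$ is an equality. So each of them is an equality, and $M$ and $M_1$ have the same number of positive eigenvalues.

Because $M_1$ is invertible, the whole space is the direct sum of $\operatorname{ran}\iota$ and $\ker(\iota^*M)$. These summands are orthogonal for the Hermitian form of $M$. By Sylvester's law of inertia, that form is negative definite on the second summand.

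Given $Y=(Y_b)_b$, write $M^{-1}Y=\iota Z_1+Z_2$ with $Z_2\in\ker(\iota^*M)$. Then $\iota^*Y=M_1Z_1$, and

$$\langle Y,M^{-1}Y\rangle=\langle Z_1,M_1Z_1\rangle+\langle Z_2,MZ_2\rangle\le\langle\iota^*Y,M_1^{-1}\iota^*Y\rangle\le\frac{\|\iota^*Y\|^2}{K-D(k+z)}.$$

Since $\iota^*Y=\sum_b\pi_bY_b$, this is the claimed inequality. $\square$

### A.2 A Matching Algorithm

The following algorithm combines negative curvature search with regularized Newton steps, as in [4, 25].

**Proposition 2.** *For $n,\kappa,\mathcal N\ge2$, a point satisfying (1) can be found with probability at least $2/3$ using $O(\mathcal N\sqrt\kappa\log(n\kappa\mathcal N))$ queries to $U_f$.*

*Proof.* By Fact 3, $O(1)$ queries give a gradient to any prescribed accuracy and confidence. A difference quotient of two gradients then gives a Hessian-vector product to any prescribed accuracy. We use only fixed polynomial recurrences on bounded inputs, and the estimates below have constant slack. So these errors can be made negligible, and we describe the algorithm with exact values.

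Put $\gamma:=\sqrt{\rho\epsilon}$ and $\eta:=\gamma/(4\rho)$. Start at $x=0$, write $H=\nabla^2f(x)$, and repeat the following two steps.

*Step 1.* Draw a uniformly random unit vector $\xi$, and compute

$$w:=\mathrm T_t\big(I-(H+\tfrac38\gamma I)/\ell\big)\,\xi,$$

where $\mathrm T_t$ is the Chebyshev polynomial of degree $t$. If $\|w\|\ge1$ and $\langle w,Hw\rangle\le-\frac\gamma4\|w\|^2$, move a distance $\eta$ along whichever of $\pm w$ is not uphill, and start a new iteration. This decreases $f$ by at least $\gamma\eta^2/8-\rho\eta^3/6=\gamma\eta^2/12$.

Suppose that $\lambda_{\min}(H)\le-\gamma/2$. The polynomial has absolute value at most $1$ at eigenvalues of $H$ above $-\frac38\gamma$. At $\lambda_{\min}(H)$ it is at least $\frac12e^{\Omega(t/\sqrt\kappa)}$. With probability at least $1-\delta$, the overlap of $\xi$ with a bottom eigenvector is at least $\delta/(2\sqrt n)$. So some $t=O(\sqrt\kappa\log(n\kappa/\delta))$ ensures $\|w\|^2\ge32\kappa$. In that case

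$$\langle w,Hw\rangle\le-\tfrac38\gamma(\|w\|^2-1)+\ell\le-0.33\,\gamma\|w\|^2,$$

and the test succeeds.

*Step 2.* If the test fails, we may therefore assume that $H\succeq-\frac\gamma2I$. Smoothness gives $\|\nabla f(x)\|\le\sqrt{2\ell\Delta}=\epsilon\sqrt{2\kappa\mathcal N}$. Using $O(\sqrt\kappa\log(\kappa\mathcal N))$ products, Chebyshev iteration finds $y$ with

$$\|(H+\gamma I)y+\nabla f(x)\|\le\epsilon/24.$$

If $\|y\|\le\eta$, output $x+y$. Its gradient has norm at most $\epsilon/24+\gamma\eta+\rho\eta^2/2<\epsilon$, and its Hessian is at least $-\frac34\gamma I$.

Otherwise, move by $y':=\eta y/\|y\|$. We have

$$\langle\nabla f(x),y'\rangle\le-\langle y',(H+\gamma I)y'\rangle+\epsilon\eta/24,$$

so $f$ decreases by at least $(\frac12-\frac16-\frac1{24})\gamma\eta^2$.

Every move decreases $f$ by $\Omega(\epsilon^{3/2}/\sqrt\rho)$, so $O(\mathcal N)$ iterations suffice. Taking $\delta$ to be a small constant multiple of $1/\mathcal N$ completes the proof. $\square$

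### A.3 Existing Lemmas

Write $V_\lambda$ for the irreducible representation of $O(h)$ with Young diagram $\lambda$, and $F_\lambda$ for the corresponding representation of $GL_k$.

**Fact 1** ([22, Rule 2.1.2] and [23]). *Suppose that $\lambda$ has at most $k$ rows and $h\ge2k+2$. Then $V_\lambda\otimes\mathbb C^h$ is the direct sum of the $V_{\lambda'}$ for which $\lambda'$ is obtained by adding or removing one box, each occurring once. For any diagram $\lambda$ with at most $h/2$ rows, the Casimir operator $-\sum_{i<j}J_{ij}^2$ acts on $V_\lambda$ by*

$$c_\lambda=\sum_i\lambda_i(\lambda_i+h-2i).$$

**Fact 2** ([22, Theorems 3.1 and 3.2(a)] and the Pieri rule). *For $h\ge2k$, the polynomials on $\mathbb R^{h\times k}$ decompose, as a graded $O(h)$-module, as*

$$\mathcal I\otimes\bigoplus_\lambda V_\lambda\otimes F_\lambda.$$

*Here $\mathcal I$ is the ring of invariants, $\lambda$ ranges over diagrams with at most $k$ rows, and $V_\lambda\otimes F_\lambda$ lies in degree $|\lambda|$. Moreover, $F_{\lambda'}\otimes\mathbb C^k$ is the direct sum of the $F_\lambda$ for which $\lambda$ has at most $k$ rows and is obtained from $\lambda'$ by adding one box.*

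**Fact 3** (Jordan's algorithm [8], in the form of [1, Lemma 5]). *Let $f$ have an $\ell$-Lipschitz gradient, and let its evaluation oracle have error at most $\delta_q$. For every $a>1$, one query yields a vector within distance $400\,a\,n\sqrt{\delta_q\ell}$ of $\nabla f(x)$, except with probability at most $n/(a-1)$.*

With the exact oracle $U_f$, the parameter $\delta_q$ in Fact 3 may be taken arbitrarily small.
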